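\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\bP}{\mathbf{P}}

\begin{document}

\title[Kato's criterion for the Boltzmann equation]{Kato's Criterion for the Incompressible Euler limit of the Boltzmann equation with Diffuse Boundary}
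\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a kinetic version of Kato's criterion for the hard sphere Boltzmann equation in a smooth bounded domain with diffuse reflection. Renormalized solutions with well-prepared data converge to a smooth incompressible Euler flow with heat convection if and only if their entropy production vanishes in a boundary layer of width $1/\mathrm{Re}$. For $\mathrm{Re}\le \mathrm{Ma}^{-q}$ with $q<1/4$, nothing is assumed on the solutions beyond the entropy inequality. In this range the result answers a question of Bardos, Golse and Paillard. For isothermal flows we also obtain the criterion with no relation between $\mathrm{Re}$ and $\mathrm{Ma}$, for locally conservative solutions with hydrodynamic bounds in the layer. Both results extend to Maxwell's accommodation condition.
\end{abstract}

\maketitle
\tableofcontents

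\section{Introduction}

A gas with a short mean free path and a slow bulk motion is expected to behave as an incompressible fluid, and as an ideal one if the Reynolds number is large. A solid wall makes the last expectation doubtful, because the gas adheres to the wall while an ideal fluid slides along it. In this paper we characterize, by a single kinetic quantity, the situations in which the ideal description is correct.

Let $\Omega\subset\R^3$ be a smooth bounded domain with outward normal $n$, and let $F(t,x,v)\ge0$ be the distribution function of the gas. We scale the Strouhal, Mach and Knudsen numbers as
\[
\mathrm{St}=\mathrm{Ma}=\e,\qquad \mathrm{Kn}=\kappa\e,\qquad \kappa=\kappa(\e)\to0\ \text{ as }\e\to0,
\]
so that $\mathrm{Re}=1/\kappa$. The Boltzmann equation for hard spheres is then
\begin{equation}\label{B}
\e\p_tF+v\cdot\nabla_xF=\frac1{\kappa\e}Q(F,F),\qquad
Q(F,F)=\int_{\R^3}\!\int_{\mathbb S^2}|(v-v_*)\cdot\omega|(F'F'_*-FF_*)\dd\omega\dd v_*,
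\end{equation}
with $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v_*+((v-v_*)\cdot\omega)\omega$. Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $G=F/\mu$. For $x\in\p\Omega$ and $n\cdot v<0$ we impose Maxwell's condition
\begin{equation}\label{BC}
G(t,x,v)=(1-\alpha)G(t,x,v-2(n\cdot v)n)+\alpha\bar G(t,x),\qquad
\bar G:=\sqrt{2\pi}\int_{n\cdot v>0}F\,(n\cdot v)\dd v .
\end{equation}
Diffuse reflection is the case $\alpha=1$. The candidate limit is a smooth solution on $[0,T]\times\bar\Omega$ of the Euler equations with heat convection,
\begin{equation}\label{Euler}
\begin{gathered}
\p_tu_E+u_E\cdot\nabla u_E+\nabla p_E=0,\qquad \nabla\cdot u_E=0,\qquad u_E\cdot n|_{\p\Omega}=0,\\
\p_t\theta_E+u_E\cdot\nabla\theta_E=0 .
\end{gathered}
\end{equation}
Neither $u_E$ nor $\theta_E$ is required to vanish on the wall.

The derivation of fluid equations from the renormalized solutions of DiPerna and Lions \cite{DL} began with \cite{BGL}. Without a boundary, the isothermal Euler limit was completed by Saint-Raymond \cite{SR}, following Lions and Masmoudi \cite{LM}. Bardos, Golse and Paillard \cite{BGP} extended it to \eqref{BC} for nearly specular walls, $\alpha=o(\e)$; see also \cite{Go}. For diffuse walls the available results construct particular solutions from analytic data in a half space. Jang and Kim \cite{JK}, and Cao, Jang and Kim \cite{CJK} with heat convection, pass through a no-slip Navier-Stokes flow and take $\e$ exponentially small in terms of $\kappa$. Kim and Nguyen \cite{KN} and Jiang, Wang, Wu and Zhang \cite{JWWZ} justify Prandtl expansions for shear flows.

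For general smooth data the inviscid limit is undecided even for the Navier-Stokes equations. There one has the theorem of Kato \cite{Kato}: Leray solutions converge to the Euler flow exactly when their energy dissipation vanishes in a layer whose width is proportional to the viscosity. Versions for compressible fluids appear in \cite{Su,BN} and, at low Mach number, in \cite{BNR}, whose condition also involves a weighted norm of the momentum. On the kinetic side, it is observed at the end of \cite{BGP} that convergence to Euler forces the entropy production and the Darroz\`es-Guiraud information to vanish, and the converse is raised as a question. We know of no answer to it in any scaling. Our purpose is to prove this converse, localized to Kato's layer.

We first fix the class of solutions. Set $\hbar(s)=s\log s-s+1$ and $\mathrm d\Xi=|(v-v_*)\cdot\omega|\dd\omega\dd v_*\dd v$, and define
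\[
H(F|M)=\int_{\R^3}\hbar(F/M)M\dd v,\qquad D(F)=\frac14\int(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}\dd\Xi .
\]
We abbreviate $H=H(F|\mu)$ and $D=D(F)$. On $\gamma_+=\{(x,v):x\in\p\Omega,\ n\cdot v>0\}$ we use the measure $\mathrm d\gamma=(n\cdot v)\dd S_x\dd v$. The scaled entropy, entropy production and Darroz\`es-Guiraud information are
\[
\cH(t)=\frac1{\e^2}\int_\Omega H,\qquad
\cD(t)=\frac1{\kappa\e^4}\int_0^t\!\!\int_\Omega D,\qquad
\cW(t)=\frac\alpha{\e^3}\int_0^t\!\!\int_{\gamma_+}\big(\hbar(G)-\hbar(\bar G)\big)\mu\dd\gamma\dd s .
\]
By a \emph{renormalized solution} we mean a nonnegative $F\in C([0,\infty);L^1(\Omega\times\R^3))$, with a trace obeying \eqref{BC}, that has two properties. First, whenever $\beta\in C^1([0,\infty))$ and $\beta'$ has compact support,
\begin{equation}\label{ren}
(\e\p_t+v\cdot\nabla_x)\beta(G)=\frac1{\kappa\e}\beta'(G)\frac{Q(F,F)}{\mu}
\end{equation}
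holds weakly, the trace of $\beta(G)$ being $\beta$ of the trace of $G$. Second,
\begin{equation}\label{ent}
\cH(t)+\cD(t)+\cW(t)\le\cH(0)\qquad\text{for all }t\ge0 .
\end{equation}
Mischler \cite{Mi} proved that such a solution exists for every initial datum with $\cH(0)<\infty$; see \cite[Proposition 2.1]{JM} for this formulation. We assume throughout that, for a fixed $C_0$,
\begin{equation}\label{stand}
\cH(0)\le C_0,\qquad \e/C_0\le\alpha\le1 .
\end{equation}
This is the range of $\alpha$ left out by \cite{BGP}.

The distance from $F$ to the Euler flow is measured by
\[
\cE(t)=\frac1{\e^2}\int_\Omega H(F|M_E)\dd x,\qquad M_E=\mu e^{\e g_E},\qquad g_E=u_E\cdot v+\theta_E\frac{|v|^2-5}2 .
\]
Up to $O(\e^2)$, the Maxwellian $M_E$ has density $1-\e\theta_E$, velocity $\e u_E$ and temperature $1+\e\theta_E$. With $d(x)=\operatorname{dist}(x,\p\Omega)$, Kato's layer is $\Omega_\kappa=\{x\in\Omega:d(x)<\kappa\}$, and the quantity in our criterion is
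\begin{equation}\label{K}
\cK=\frac1{\kappa\e^4}\int_0^T\!\!\int_{\Omega_\kappa}D\dd x\dd t+\frac\e\alpha\cW(T).
\end{equation}
If $\alpha/\e\to\infty$, in particular for diffuse reflection, the last term tends to zero by \eqref{ent}. We work under either of the following hypotheses.

\begin{itemize}
\item[\textbf{(A)}] $\kappa\ge\e^q$ for a fixed $0<q<1/4$.
\item[\textbf{(B)}] $\theta_E=0$, the solution satisfies the local conservation laws of mass and momentum in the sense of distributions in $(0,T)\times\Omega$, and for a fixed $\Lambda$,
\[
\int F\dd v\ge\Lambda^{-1},\qquad \int F\,(1+|v|^3+|\log F|)\dd v\le\Lambda\qquad\text{a.e. in }(0,T)\times\Omega_\kappa .
\]
\end{itemize}
Hypothesis (A) puts no condition on the solution. Hypothesis (B) puts none on the rate at which $\kappa\to0$, and it permits fluctuations $1/\e$ times larger than the Euler flow.

\begin{theorem}[Informal statement]
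Assume \textup{(A)} or \textup{(B)}, and let $\cE(0)\to0$. Then renormalized solutions converge to the Euler flow on $[0,T]$ if and only if $\cK\to0$.
\end{theorem}

Theorem \ref{main} in Section \ref{s:main} gives the precise version, with a rate. We do not settle the case $\kappa\le\e^{1/4}$ for renormalized solutions outside (B).

We now describe the proof. As in \cite{JK,CJK}, the gas is compared with an intermediary flow that adheres to the wall, and the losses in $1/\kappa$ caused by working around the global Maxwellian can be paid for by the smallness of $\e$. Our intermediary is Kato's correction of the Euler flow. A Hilbert expansion cannot describe an arbitrary renormalized solution, so we show directly that its truncated moments have the properties of a no-slip Navier-Stokes-Fourier flow which Kato's argument needs. Since the intermediary has gradient $1/\kappa$, the errors must be $o(\kappa)$, and qualitative compactness does not suffice.

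Section \ref{s:B} provides these estimates. The main difficulty comes from points of very large density, where the collision frequency is uncontrolled. We prove that $D$ bounds the squared Hellinger distance to the Maxwellians linearly, with no a priori bound on $F$ (Proposition \ref{p:hell}). We then renormalize in a narrow window $|G-1|\le2\eta$. A Maxwellian far from $\mu$ enters this window only on a thin shell of velocities, and this gains a factor $\eta$ at the dense points.

Section \ref{s:F} replaces the Poincar\'e inequality of Kato's proof, which is unavailable because the velocity field has neither a gradient in $L^2$ nor a zero trace. We observe the same piece of the wall from one position at two different times. The unknown wall density cancels in the difference, while velocity and temperature can still be read off (Proposition \ref{p:poinc}).

Several ingredients have older sources. The control of conservation defects by entropy production comes from \cite{GL,GSR2}, and we use square roots as in \cite{GSR2}. Lemma \ref{l:bad} is a quantitative form of the dispersion argument of \cite{GSR1}, and Lemma \ref{l:flux} is a version of the flux estimate of \cite{SR}.

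\smallskip\noindent\emph{Notation.} We write $\la v\ra=\sqrt{1+|v|^2}$, $B_r=\{|v|\le r\}$ and $A(v)=v\otimes v-\frac13|v|^2I$. The inner product and norm of $L^2(\mu\dd v)$ are $\la\cdot,\cdot\ra$ and $|\cdot|_\mu$, and $\|\cdot\|$ is the norm of $L^2(\mu\dd v\dd x)$. The orthogonal projection onto $\cN=\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}$ is $\bP$. Constants in $\lesssim$ may depend on $\Omega$, $T$, $C_0$, the Euler flow, and $q$ or $\Lambda$. The symbol $\lessapprox$ allows in addition a fixed power of $|\log\e|$. We always take $\e$ and $\kappa$ small.

\section{Boltzmann estimate}\label{s:B}

\subsection{Distance to the Maxwellians}

In this subsection $F\ge0$ is a function of $v$ alone and all constants are universal. Put
\[
J=\sqrt{F'F_*'}-\sqrt{FF_*},\quad \fd(v)=\iint J^2|(v-v_*)\cdot\omega|\dd\omega\dd v_*,\quad \nu_F(v)=2\pi\int|v-v_*|F_*\dd v_* .
\]
From $4(\sqrt a-\sqrt b)^2\le(a-b)\log(a/b)$ and $F'F_*'-FF_*=J^2+2J\sqrt{FF_*}$ we get
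\begin{equation}\label{Qb}
\int\fd\dd v\le D,\qquad \iint|F'F_*'-FF_*|\,|(v-v_*)\cdot\omega|\dd\omega\dd v_*\le\fd+2\sqrt{F\nu_F\fd}.
\end{equation}
Young's inequality $|s-1|y\le\hbar(s)+e^y-1-y$, valid for $s,y\ge0$, gives
\begin{equation}\label{young}
|G-1|\la v\ra^2\lesssim\hbar(G)+e^{|v|^2/4},\qquad \int\la v\ra^2F\lesssim1+H,\qquad\int\la v\ra|F-\mu|\lesssim\sqrt H+H .
\end{equation}
For the last bound one takes $y=\min(1,\sqrt H)\la v\ra$.

We use two classical facts \cite{CIP}. A positive, continuous, integrable solution of $F'F_*'=FF_*$ is a Maxwellian. For a Maxwellian $\cM$ and $\varphi\in L^2(\la v\ra\cM\dd v)$ orthogonal to $\cN$ in $L^2(\cM\dd v)$,
\begin{equation}\label{gap}
\int\cM\cM_*(\varphi'+\varphi_*'-\varphi-\varphi_*)^2\dd\Xi\ge c\int\varphi^2\la v\ra\cM\dd v ,
\end{equation}
where $c>0$ is locally uniform in the parameters of $\cM$, by translation and scaling.

\begin{proposition}\label{p:hell}
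If $\int\la v\ra F<\infty$, there is a function $\cM$, either a Maxwellian or zero, such that
\begin{equation}\label{hell}
\int(\sqrt F-\sqrt\cM)^2(\nu_F+\nu_\cM)\dd v\lesssim\int J^2\dd\Xi\le D .
\end{equation}
\end{proposition}

The corresponding bound for the relative entropy is Cercignani's conjecture, which fails for hard spheres; see \cite{DMV}. Our proof combines compactness with linearization, in the manner of Bianchi and Egnell \cite{BE}.

\begin{proof}
Both sides scale alike under $F\mapsto aF(b(\cdot-v_0))$. We may therefore assume
\[
\int F=1,\qquad\int vF=0,\qquad\iint|v-v_*|FF_*=1 .
\]
Then $\int|v|F\le1$ by Jensen's inequality, $\nu_F\lesssim\la v\ra$, and $\cM=0$ makes the left side of \eqref{hell} equal to $2\pi$. Suppose that $F_k$ is normalized and violates \eqref{hell}, with constant $k$, for every $\cM$. Then $\int J_k^2\dd\Xi\to0$, and by Cauchy-Schwarz
\begin{equation}\label{TV}
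\int|F_k'F_{k*}'-F_kF_{k*}|\dd\Xi\to0 .
\end{equation}
Along a subsequence, $F_k$ converges weakly to a probability measure $F_\infty$.

The collision map $\mathsf c_\omega:(v,v_*)\mapsto(v',v_*')$ is the orthogonal involution that exchanges $v\cdot\omega$ and $v_*\cdot\omega$. We recall that if $\omega$ has the probability density
\begin{equation}\label{dens}
|(v-v_*)\cdot\omega|\big/(2\pi|v-v_*|),
\end{equation}
then each of $v',v_*'$ is uniformly distributed on the sphere with diameter $[v,v_*]$.

\smallskip\textbf{Step 1: $F_\infty$ is a Maxwellian.} By \eqref{TV}, the measure $|(v-v_*)\cdot\omega|\,F_\infty\otimes F_\infty\otimes\mathrm d\omega$ is invariant under collisions. Since $\mathsf c_\omega$ is the identity where the weight vanishes, $F_\infty\otimes F_\infty$ is $\mathsf c_\omega$-invariant for almost every $\omega$, and by continuity for all $\omega$. The smooth positive function $F_\infty*\mu$ inherits this property, so it is a Maxwellian. Taking Fourier transforms, we see that $F_\infty$ is a Maxwellian or a Dirac mass.

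Suppose $F_\infty=\delta_{v_0}$, and let $O=\{|v-v_0|>1/10\}$. Then $\int\mathbf 1_{v,v_*\in O}F_kF_{k*}\dd\Xi\lesssim\int_OF_k\to0$. By \eqref{TV} and a change of variables,
\[
\int\mathbf 1_{v',v_*'\in O}F_kF_{k*}\dd\Xi\to0 .
\]
But if $|v-v_*|\ge1/2$, both $v'$ and $v_*'$ lie in $O$ with probability at least $1/2$ under \eqref{dens}. Such pairs carry at least half of $\iint|v-v_*|F_kF_{k*}=1$. This is a contradiction.

\smallskip\textbf{Step 2: strong convergence.} The measure $F_\infty\otimes F_\infty\otimes\mathrm d\omega$ does not charge $\{(v-v_*)\cdot\omega=0\}$. Splitting according to whether $|(v-v_*)\cdot\omega|\le s$, and letting $k\to\infty$ and then $s\to0$, we remove the weight from \eqref{TV}:
\begin{equation}\label{TV2}
\int_{\mathbb S^2}\big\|(F_k\otimes F_k)\circ\mathsf c_\omega-F_k\otimes F_k\big\|_{L^1(\R^6)}\dd\omega\to0 .
\end{equation}
Along a subsequence the integrand tends to zero for almost every $\omega$. Choose three orthogonal such directions as coordinate axes, and denote marginals by superscripts. Integration in $v_*$ shows that $F_k-F_k^1F_k^{23}$ and $F_k-F_k^2F_k^{13}$ tend to zero in $L^1$. Integrating the second expression in $v_1$ and inserting the result in the first, we find
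\[
\|F_k-F_k^1F_k^2F_k^3\|_{L^1}\to0 .
\]

Next let $(v,v_*)$ have the law $F_k\otimes F_k$, and let $\omega$ have the density \eqref{dens}, which is bounded and invariant under collisions. By \eqref{TV2}, the law of $v'$ differs from $F_k$ by $o(1)$ in $L^1$. The projection of the uniform measure of a sphere on an axis is uniform on an interval. Hence
\[
F_k^i=\iint U_i(v,v_*)F_kF_{k*}\dd v\dd v_*+o(1)\quad\text{in }L^1(\R),
\]
where $U_i(v,v_*)$ is the uniform probability density on the interval with center $(v_i+v_{*i})/2$ and length $|v-v_*|$. As a map into $L^1(\R)$, $U_i$ is bounded, and it is continuous off the diagonal, a null set for $F_\infty\otimes F_\infty$. So these integrals converge in $L^1(\R)$. Therefore $F_k\to F_\infty$ in $L^1$, and $\sqrt{F_k}\to\sqrt{F_\infty}$ in $L^2$.

\smallskip\textbf{Step 3: linearization.} Let $\cM_k$ minimize $\|\sqrt{F_k}-\sqrt\cM\|_{L^2}$ among Maxwellians whose parameters lie in a fixed compact neighborhood of those of $F_\infty$. Then $\cM_k\to F_\infty$ and $r=\sqrt{F_k}-\sqrt{\cM_k}\to0$ in $L^2$. For large $k$ the minimum is interior, so $\varphi=r/\sqrt{\cM_k}$ is orthogonal to $\cN$ in $L^2(\cM_k\dd v)$. Moreover
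\[
J_k=\sqrt{\cM_k\cM_{k*}}\,(\varphi'+\varphi_*'-\varphi-\varphi_*)+r'r_*'-rr_*,\qquad \int r^2r_*^2\dd\Xi\lesssim\|r\|_{L^2}^2\int r^2\la v\ra .
\]
By \eqref{gap}, $\int r^2\la v\ra\lesssim\int J_k^2\dd\Xi$ for large $k$. Since $\nu_{F_k}+\nu_{\cM_k}\lesssim\la v\ra$, this contradicts the choice of $F_k$.
\end{proof}

In the next three lemmas $H<\infty$, and $\cM$ is given by Proposition \ref{p:hell}. We say that $F$ is \emph{$\lambda$-good} if
\[
D\le\lambda^2\qquad\text{and}\qquad|\{v\in B_1:|G-1|\le\lambda\}|\ge|B_1|/10 .
\]

\begin{lemma}\label{l:good}
There are $\lambda_0,c_1>0$ and $C_1\ge1$ with the following properties for $0<\lambda\le\lambda_0$. If $H\le c_1\lambda^2$ and $D\le\lambda^2$, then $F$ is $\lambda$-good. If $F$ is $\lambda$-good, then $\cM=\mu e^\ell$ with $\ell\in\cN$, and
\[
|\ell|_\mu\lesssim\lambda,\qquad\int(\sqrt F-\sqrt\cM)^2\la v\ra\lesssim D,\qquad|\{v\in B_1:|G-1|>C_1\lambda\}|\lesssim D/\lambda^2 .
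\]
\end{lemma}

\begin{proof}
The first assertion holds because $\hbar(G)\gtrsim\lambda^2$ where $|G-1|>\lambda$. A $\lambda$-good function is bounded below on a tenth of $B_1$. Hence $\nu_F\gtrsim\la v\ra$, and \eqref{hell} gives the middle bound. By Chebyshev's inequality, $|\sqrt{\cM/\mu}-1|\lesssim\lambda$ on a twentieth of $B_1$. So $\cM\ne0$, and $|\ell(v)|\lesssim\lambda$ on that set. By compactness of the unit sphere of $\cN$, the measure of $\{v\in B_1:|\xi(v)|\le s\}$ tends to zero with $s$, uniformly over $\xi\in\cN$ with $|\xi|_\mu=1$. Thus $|\ell|_\mu\lesssim\lambda$. The last bound follows from the other two by Chebyshev's inequality.
\end{proof}

\begin{lemma}[Dense points]\label{l:dense}
Let $R\ge2$, $0<\eta\le1/100$ and $W=\{v\in B_R:|G-1|\le2\eta\}$. There is a universal $C_2$ such that, if $N_F:=\int\la v\ra F\ge C_2$, then
\[
\int_WF\nu_F\dd v\lesssim R^4\eta H+\eta^{-2}D .
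\]
\end{lemma}

\begin{proof}
For large $C_2$ we have $N_F\lesssim H$ by \eqref{young}. Also $F\nu_F\lesssim N_F\la v\ra\mu$ on $W$. On the part of $W$ where $|\sqrt{\cM/\mu}-1|>4\eta$ we have $F\lesssim\eta^{-2}(\sqrt F-\sqrt\cM)^2$, so this part contributes $O(\eta^{-2}D)$ by \eqref{hell}. Let $W'$ be the rest of $W$, and suppose it is not empty. Then $\cM=\mu e^\ell$ with $\ell=a+b\cdot v+c|v|^2$, and $|\ell|\le10\eta$ on $W'$.

If $|b|+|c|\le R^{-2}$, then $|a|\le2$, so that $\nu_\cM\gtrsim\la v\ra$ and $\int\la v\ra\cM\lesssim1$. By \eqref{hell}, $N_F\lesssim1+D$. For large $C_2$ this means $N_F\lesssim D$, and the claim follows.

If $|b|+|c|>R^{-2}$, it suffices to show $|W'|\lesssim R^4\eta$. When $|b|\ge4R|c|$, the derivative of $\ell$ in the direction of $b$ is at least $|b|/2\gtrsim R^{-2}$ on $B_R$, and the bound follows from Fubini's theorem. When $|b|<4R|c|$, we have $|c|\gtrsim R^{-3}$ and $\ell=c|v-v_0|^2+\text{const}$ with $|v_0|\le2R$. On $W'$ the quantity $|v-v_0|^2\le9R^2$ then stays in an interval of length $20\eta/|c|$. Hence $|W'|\lesssim R\eta/|c|\lesssim R^4\eta$.
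\end{proof}

The last lemma is needed only under (B).

\begin{lemma}\label{l:flux}
$|\int A(v)F\dd v|\lesssim H+\sqrt D$.
\end{lemma}

\begin{proof}
Let $\lambda^2=\max(H/c_1,D)$, which we may assume positive. If $\lambda$ exceeds a small constant, use \eqref{young}. Otherwise Lemma \ref{l:good} applies, and $|\int A\cM|\lesssim\lambda^2$ because $A\perp\cN$. It remains to bound $\int|v|^2|F-\cM|$. The set where $G\le e^{2+|v|^2/4}$ contributes $O(\sqrt D)$, by Cauchy-Schwarz and $|F-\cM|=|\sqrt F-\sqrt\cM|(\sqrt F+\sqrt\cM)$. On its complement, $\cM\le F$ and $|v|^2F\le4\hbar(G)\mu$.
\end{proof}

\subsection{Renormalization in a narrow window}

From now on $F$ is a renormalized solution. By \eqref{ent} and \eqref{stand},
\begin{equation}\label{apr}
\sup_t\int_\Omega H\lesssim\e^2,\qquad\int_0^\infty\!\!\int_\Omega D\lesssim\kappa\e^4,\qquad\cK\lesssim1 .
\end{equation}
Let $g=(G-1)/\e$. Expanding $H(F|M_E)=H-\e\int Fg_E+\int(e^{\e g_E}-1)\mu$, we obtain
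\begin{equation}\label{Eid}
\cE=\cH-\int_\Omega\la g,g_E\ra\dd x+\frac12\|g_E\|^2+O(\e).
\end{equation}
Here $\|g_E\|^2=\int_\Omega(|u_E|^2+\frac52\theta_E^2)$ does not depend on time. We set
\[
\eta=\e^{1/4},\qquad R=|\log\e|,\qquad\lambda=\eta/R^3,\qquad\delta=\eta/\kappa .
\]
Choose $\beta\in C^1$ with $0\le\beta'\le1$, such that $\beta(s)=s-1$ for $|s-1|\le\eta$ and $\beta'(s)=0$ for $|s-1|\ge2\eta$. Then $|\beta(s)-\beta(s')|\lesssim|\sqrt s-\sqrt{s'}|$. Define
\[
h=\e^{-1}\beta(G)\mathbf 1_{B_R},\qquad\text{so that }|h|\le2\eta/\e .
\]

\begin{lemma}\label{l:static}
For $0\le t\le T$, and with no condition on $\kappa$,
\[
\|h\|\lesssim1,\qquad\iint|g-h|\la v\ra^2\mu\dd v\dd x\lesssim\eta,\qquad\|h-g_E\|^2\lesssim\cE+\eta .
\]
\end{lemma}

\begin{proof}
We have $\hbar(s)\ge\frac12(1-C\eta)\beta(s)^2$, by Taylor's formula for $|s-1|\le2\eta$ and by monotonicity elsewhere. Hence $\frac12\|h\|^2\le\cH+C\eta$. Since $|s-1-\beta(s)|\lesssim\hbar(s)/\eta$, the ball $B_R$ contributes $O(R^2\e/\eta)$ to the second quantity. Its complement contributes $O(\e)$ by \eqref{young}. Now \eqref{Eid} becomes $\cE=(\cH-\frac12\|h\|^2)+\frac12\|h-g_E\|^2+O(\eta)$, which gives the third bound.
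\end{proof}

For the rest of Section \ref{s:B} we assume (A), so that $\eta\le\delta\le\e^{1/4-q}$.

\begin{lemma}\label{l:source}
The function $S=(\e\p_t+v\cdot\nabla_x)h$ satisfies $|S|\le S_1+S_2$, where $S_1\ge0$ and
\[
S_2=\frac C{\kappa\e^2}\Big(\frac{\la v\ra\fd}\mu\Big)^{1/2},\qquad\int_0^{T+1}\!\!\iint S_1\mu\dd v\dd x\dd t\lessapprox\e\sqrt\delta .
\]
\end{lemma}

\begin{proof}
By \eqref{ren} and \eqref{Qb}, $\mu|S|\le(\kappa\e^2)^{-1}\mathbf 1_W(\fd+2\sqrt{F\nu_F\fd})$. Where $N_F<C_2$, the square root term is at most $\mu S_2$. Let $\mu S_1$ be all that remains. Lemma \ref{l:dense} gives
\[
\int S_1\mu\dd v\lessapprox(\kappa\e^2)^{-1}\big(D/\eta+\sqrt{\eta HD}\big).
\]
By \eqref{apr}, the space-time integral of the right side is $O(\e^2/\eta+\e\sqrt\delta)$. Finally $\e/\eta=\eta^3\le\sqrt\delta$.
\end{proof}

\subsection{The exceptional set}

Let $\cB$ be the set of $z=(t,x)\in(0,T)\times\Omega$ at which $F$ is not $\lambda$-good. The bounds \eqref{apr} alone give $|\cB|\lesssim\e^2/\lambda^2$. Transport improves this considerably.

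\begin{lemma}\label{l:bad}
$|\cB|\lessapprox\e^2\kappa\delta$.
\end{lemma}

\begin{proof}
We work in $(0,T+1)\times\Omega$. Put $\lambda'=\lambda/(2C_1)$, and let
\[
E=\{z:H>c_1\lambda'^2\},\qquad Z=\{(z,v):z\notin E,\ v\in B_1,\ |G-1|>\lambda/2\}.
\]
The section of $Z$ over $z$ has measure $O(D/\lambda^2)$. This follows from Lemma \ref{l:good} if $D\le\lambda'^2$, and is trivial otherwise. Thus $|Z|\lesssim\kappa\e^4/\lambda^2$. The time slices of $E$ satisfy $|E_t|\lesssim\e^2/\lambda^2$. If $r$ is a large constant multiple of $(\e/\lambda)^{2/3}$, we therefore have
\[
|E_t|\le r^3|B_1|/10\quad\text{for every }t,\qquad r\lessapprox\eta^2 .
\]

Write $z^s=(t+\e s,x+sv)$. Fix $z\in\cB$ with $D(z)\le\lambda^2$, and consider $v\in B_1$.
\begin{itemize}
\item For at least a third of these velocities, $x+sv\in\Omega$ for $0\le s\le r$, since $\p\Omega$ is smooth.
\item For at most a tenth of them, $z^r\in E$.
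\item For at most a tenth of them, $|G(z,v)-1|\le\lambda$.
\end{itemize}
So for more than a tenth of $B_1$ the segment stays in $\Omega$, $z^r\notin E$ and $|G(z,v)-1|>\lambda$. For such $v$, either $(z^r,v)\in Z$ or
\[
\frac\lambda2\le\e|h(z^r,v)-h(z,v)|\le\e\int_0^r(S_1+S_2)(z^s,v)\dd s .
\]
Here we use that $h$ is absolutely continuous along almost every characteristic, as $S$ is integrable. For fixed $s$ and $v$, the map $z\mapsto z^s$ is a translation. With norms taken over $(0,T+1)\times\Omega\times B_1$, we have $\|S_2\|_{L^2}^2\lesssim1/\kappa$, and Chebyshev's inequality yields
\[
|\cB|\lesssim\frac{\kappa\e^4}{\lambda^2}+\frac{\e^2r^2}{\lambda^2}\|S_2\|_{L^2}^2+\frac{\e r}\lambda\|S_1\|_{L^1}\lessapprox\e^2\kappa\,(\eta^6+\delta^2+\delta^{3/2}).\qedhere
\]
\end{proof}

\subsection{Conservation defects and fluxes}

\begin{proposition}\label{p:clos}
Assume \textup{(A)}. Fix $\xi\in\cN$ and a polynomial $\zeta\perp\cN$. With integrals over $(0,T)\times\Omega$,
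\begin{gather}
\frac1\e\iint|\la S,\xi\ra|\lessapprox\sqrt\delta,\label{c1}\\
\iint|h-\bP h|_\mu^2\lessapprox\eta^2,\label{c2}\\
\Big|\frac1\e\la h,\zeta\ra-\frac12\la(\bP h)^2,\zeta\ra\Big|\lesssim\frac{\sqrt D}{\e^2}+\mathcal R,\qquad\text{where }\mathcal R\ge0,\quad\iint\mathcal R\lessapprox\eta .\label{c3}
\end{gather}
\end{proposition}

\begin{proof}
\textbf{Step 1: the set $\cB$.} By Lemmas \ref{l:source} and \ref{l:bad}, its contribution to \eqref{c1} is
\[
\lessapprox\e^{-1}\big(\e\sqrt\delta+|\cB|^{1/2}\kappa^{-1/2}\big)\lessapprox\sqrt\delta .
\]
Since $|h|\le2\eta/\e$, it contributes $O(\eta^2\e^{-2}|\cB|)$ to \eqref{c2}, and we may take $\mathcal R=\eta\e^{-2}$ on $\cB$.

Now fix $z\notin\cB$, and let $\cM=\mu e^\ell$ be as in Lemma \ref{l:good}. Then $\nu_F\lesssim\la v\ra$. On $B_R$ we have $|\ell|\lesssim\lambda R^2=\eta/R$, hence $|e^\ell-1|\le\eta/10$. Gaussian integrals over $|v|>R$ are smaller than any power of $\e$.

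\smallskip\textbf{Step 2: proof of \eqref{c1}.} Let $\varphi=\xi\beta'(G)\mathbf 1_{B_R}$. Then $|\varphi|\lesssim R^2$ and
\[
\kappa\e^2\la S,\xi\ra=\frac14\int(\varphi+\varphi_*-\varphi'-\varphi_*')(F'F_*'-FF_*)\dd\Xi .
\]
The integrand vanishes if all four velocities belong to $W_0=\{v\in B_R:|G-1|\le\eta\}$. By symmetry and \eqref{Qb},
\[
\kappa\e^2|\la S,\xi\ra|\lessapprox D+\Big(D\int_{W_0^c}\la v\ra F\Big)^{1/2}.
\]
On $B_R\setminus W_0$ we have $F\lesssim\eta^{-2}(\sqrt F-\sqrt\cM)^2$. Outside $B_R$ we use $F\le2\cM+2(\sqrt F-\sqrt\cM)^2$. The right side is therefore $O(D/\eta+\e^{10})$. So the complement of $\cB$ contributes $\lessapprox\e/\eta\le\sqrt\delta$ to \eqref{c1}.

\smallskip\textbf{Step 3: proof of \eqref{c2} and \eqref{c3}.} Put $\sigma=\sqrt D+\e^{10}\lesssim\lambda$. On $B_R$ we have $\beta(e^\ell)=e^\ell-1$ and $|\beta(G)-\beta(e^\ell)|\lesssim|\sqrt G-e^{\ell/2}|$. Thus, in $L^2(\mu\dd v)$,
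\[
\e h=\ell+\tfrac12\ell^2+O(|\ell|_\mu^3+\sigma).
\]
It follows that
\[
|\ell|_\mu\lesssim\e|h|_\mu+\sigma,\qquad\e\bP h=\ell+O(|\ell|_\mu^2+\sigma),\qquad(\e\bP h)^2=\ell^2+O(|\ell|_\mu^3+\sigma),
\]
where the last relation uses $\dim\cN<\infty$. Since $|\ell|_\mu\lesssim\eta$, we obtain $|h-\bP h|_\mu\lesssim\eta|h|_\mu+\sigma/\e$. This gives \eqref{c2}. Since $\la\ell,\zeta\ra=0$, we also obtain \eqref{c3}, with $\mathcal R=\eta|h|_\mu^2+\e^8$ off $\cB$.
\end{proof}

\section{Fluid estimate}\label{s:F}

\subsection{A Poincar\'e inequality in Kato's layer}

Let $\Sigma_\kappa=\{x\in\Omega:\kappa/2<d(x)<\kappa\}$. The next statement concerns the transport operator only. In it, $L^p$ norms are taken over $(0,T)\times\Omega_\kappa\times B_2$.

\begin{proposition}\label{p:poinc}
Let $f$ be bounded on $(0,T)\times\Omega_\kappa\times B_2$, with $|(\e\p_t+v\cdot\nabla_x)f|\le S_1+S_2$ and $S_1,S_2\ge0$. Let $p=a(t,x)+b(t,x)\cdot v+c(t,x)|v|^2$ be measurable, and let $w(t,x)$ be any measurable function on $(0,T)\times\p\Omega$. Then
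\[
\begin{split}
\frac1\kappa\int_0^{T-4\e\kappa}\!\!\int_{\Sigma_\kappa}(|b|^2+c^2)\lesssim{}&\frac1\kappa\|f-p\|_{L^2}^2+\kappa\|S_2\|_{L^2}^2+\|f\|_{L^\infty}\|S_1\|_{L^1}\\
&+\int_0^T\!\!\int_{\gamma_+}\mathbf 1_{B_2}|f-w|^2\dd\gamma\dd t .
\end{split}
\]
\end{proposition}

\begin{proof}
Fix $t<T-4\e\kappa$ and $x\in\Sigma_\kappa$. Let $x_b$ be the boundary point nearest to $x$, and let $\Gamma_x=\{y\in\p\Omega:|y-x_b|<\kappa/2\}$. For $y\in\Gamma_x$ we have $(y-x)\cdot n(x_b)=d(x)+O(\kappa^2)$. Hence the signed distance to $\p\Omega$ decreases strictly along the segment from $x$ to $y$. The segment thus lies in $\Omega_\kappa$ and first meets the wall at $y$.

For $\tau\in[2,3]$ and $j=0,1$, set
\[
Y=\frac{y-x}\kappa,\qquad t_j=t+j\e\kappa,\qquad v_j=\frac Y{\tau-j}.
\]
Then $|v_j|\le2$ and $v_j\cdot n(y)\gtrsim1$. The characteristics issued from $(t_0,x,v_0)$ and $(t_1,x,v_1)$ both reach $y$ at the time $t+\e\kappa\tau$. Consider
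\[
\Phi(\tau,y)=p(t_0,x,v_0)-p(t_1,x,v_1).
\]
As a function of $\tau$, it is a combination of the five linearly independent functions
\[
1,\quad\tau^{-1},\quad\tau^{-2},\quad(\tau-1)^{-1},\quad(\tau-1)^{-2}.
\]
The coefficients of $\tau^{-1}$ and $\tau^{-2}$ are $b(t,x)\cdot Y$ and $c(t,x)|Y|^2$. As $y$ ranges over $\Gamma_x$, the point $Y$ ranges over a surface which is $C^1$-close to a flat disc of radius $1/2$. The plane of this disc is at a distance between $1/2$ and $1$ from the origin. Therefore
\begin{equation}\label{rig}
(|b|^2+c^2)(t,x)\lesssim\frac1{\kappa^2}\int_{\Gamma_x}\big((b\cdot Y)^2+c^2|Y|^4\big)\dd S_y\lesssim\frac1{\kappa^2}\int_{\Gamma_x}\int_2^3\Phi^2\dd\tau\dd S_y .
\end{equation}

We subtract the same value $w(t+\e\kappa\tau,y)$ from both terms of $\Phi$. Each map $(\tau,y)\mapsto v_j$ is injective, and
\[
\mathrm dv_j=\kappa^{-2}(\tau-j)^{-3}(v_j\cdot n(y))\dd\tau\dd S_y .
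\]
Let $V_x$ be the set of $v\in B_2$ for which the ray $x+sv$ reaches $\p\Omega$ at some $s_+\le3\kappa$ without leaving $\Omega_\kappa$. With $z_j^s=(t_j+\e s,x+sv)$, \eqref{rig} gives
\[
(|b|^2+c^2)(t,x)\lesssim\sum_{j=0,1}\int_{V_x}|p(z_j^0,v)-w(z_j^{s_+})|^2\dd v .
\]
The increment of $f$ along the characteristic is bounded both by $2\|f\|_{L^\infty}$ and by $\int_0^{s_+}(S_1+S_2)\dd s$. So the last integrand is bounded by a constant times
\[
|(p-f)(z_j^0,v)|^2+\int_0^{s_+}\big(\kappa S_2^2+\|f\|_{L^\infty}S_1\big)(z_j^s,v)\dd s+|(f-w)(z_j^{s_+},v)|^2 .
\]
We integrate in $(t,x,v)$. For the middle term, we translate at fixed $s\in[0,3\kappa]$. For the last term, we parametrize by the exit time $t'$, the exit point and $s_+$, for which $\mathrm dt\dd x\dd v=\mathrm ds_+\dd\gamma\dd t'$. Each of these two terms gains a factor $3\kappa$, and the proposition follows.
\end{proof}

The boundary term will be controlled by the Darroz\`es-Guiraud information. Indeed, $\bar G$ is the mean of $G$ for the probability measure $\sqrt{2\pi}\mu\,(n\cdot v)_+\mathrm dv$. So $\hbar(G)-\hbar(\bar G)$ has the same mean as $G\log(G/\bar G)-G+\bar G\ge(\sqrt G-\sqrt{\bar G})^2$, and
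\begin{equation}\label{DG}
\frac1{\e^2}\int_0^T\!\!\int_{\gamma_+}\big(\sqrt G-\sqrt{\bar G}\big)^2\mu\dd\gamma\dd t\le\frac\e\alpha\cW(T).
\end{equation}

\subsection{The no-slip intermediary flow}

We recall Kato's construction \cite{Kato}. Since $u_E$ is divergence-free and tangent to $\p\Omega$, the associated two-form is closed and its pullback to $\p\Omega$ vanishes. The homotopy formula along normal segments gives a smooth field $\Psi(t,x)$ in a fixed collar of $\p\Omega$, with $\nabla\times\Psi=u_E$ and $\Psi|_{\p\Omega}=0$. Let $\chi(x)=\chi_0(d(x)/\kappa)$, where $\chi_0$ is smooth, vanishes on $[0,1/2]$ and equals $1$ on $[1,\infty)$. Put
\[
\tilde u=\chi u_E+\nabla\chi\times\Psi,\qquad\tilde\theta=\chi\theta_E .
\]
Then $\nabla\cdot\tilde u=0$. The pair $(\tilde u,\tilde\theta)$ vanishes where $d\le\kappa/2$ and equals $(u_E,\theta_E)$ outside $\Omega_\kappa$. Since $|\Psi|+|\p_t\Psi|\lesssim d$,
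\begin{equation}\label{corr}
|(\tilde u,\tilde\theta)|+|\p_t(\tilde u,\tilde\theta)|\lesssim1,\qquad|\nabla(\tilde u,\tilde\theta)|\lesssim1+\kappa^{-1}\mathbf 1_{\Sigma_\kappa}.
\end{equation}
By Cauchy-Schwarz, \eqref{apr} and $|\Omega_\kappa|\lesssim\kappa$, we also have
\begin{equation}\label{visc}
\int_0^T\!\!\int_\Omega\frac{\sqrt D}{\e^2}\big(1+\kappa^{-1}\mathbf 1_{\Sigma_\kappa}\big)\lesssim\sqrt\kappa+\sqrt\cK .
\end{equation}

\subsection{Balance of momentum and heat under (A)}

\begin{proposition}\label{p:A}
Assume \textup{(A)}, and let $\fe=\sqrt\cK+\sqrt\kappa+\e^{(1-4q)/16}$. For $0\le t\le T$,
\begin{equation}\label{bal}
\Big|\Big[\int_\Omega\la g,g_E\ra\dd x\Big]_0^t\Big|\lesssim\int_0^t\cE(s)\dd s+\fe .
\end{equation}
\end{proposition}

\begin{proof}
Note that $\fe\lesssim1$, and that any quantity $\lessapprox\sqrt\delta$ is $O(\fe)$. We write
\[
\bP h=\rho+u\cdot v+\theta\frac{|v|^2-3}2 .
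\]
Double integrals without limits are taken over $(0,t)\times\Omega$.

\smallskip\textbf{Step 1: the layer.} Apply Proposition \ref{p:poinc} with $f=h$, $p=\bP h$ and $w=\beta(\bar G)/\e$. By \eqref{c2} and Lemma \ref{l:source}, the first and third terms on its right side are $\lessapprox\eta\delta+\eta\sqrt\delta$. By Lemma \ref{l:source} and \eqref{DG}, the second and fourth are $O(\cK)$. The omitted time interval contributes $O(\e)$, since $\|h\|\lesssim1$. Thus
\begin{equation}\label{X}
\frac1\kappa\int_0^T\!\!\int_{\Sigma_\kappa}(|u|^2+\theta^2)\lesssim\fe^2 .
\end{equation}

\smallskip\textbf{Step 2: the constraints.} Let $\psi(t,x,\cdot)\in\cN$ be smooth and vanish near $\p\Omega$, with $|\psi|_\mu+|\p_t\psi|_\mu\lesssim1$. By \eqref{c1},
\begin{equation}\label{weak}
\Big[\int_\Omega\la h,\psi\ra\Big]_0^t=\iint\la h,\p_t\psi\ra+\frac1\e\iint\la h,v\cdot\nabla\psi\ra+O(\fe).
\end{equation}
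In particular $\iint\la h,v\cdot\nabla\psi\ra=O(\e)$.

Take first $\psi=\chi\phi$, with $\phi(t,x)$ a fixed smooth function on $[0,T]\times\bar\Omega$. Then $\iint u\cdot\nabla(\chi\phi)=O(\e)$. The term containing $\nabla\chi$ is $O(\fe)$ by \eqref{X}, and $\iint|1-\chi||u|\lesssim\sqrt\kappa$.

Take next $\psi=\theta_E\tilde u\cdot v$. Then $\la\bP h,v\cdot\nabla\psi\ra=(\rho+\theta)\tilde u\cdot\nabla\theta_E$. By \eqref{c2} and \eqref{corr}, the part $h-\bP h$ contributes $\lessapprox\eta/\sqrt\kappa\le\delta$. Replacing $\tilde u$ by $u_E$ costs $O(\sqrt\kappa)$. We have proved
\begin{equation}\label{con}
\Big|\iint u\cdot\nabla\phi\Big|+\Big|\iint(\rho+\theta)\,u_E\cdot\nabla\theta_E\Big|\lesssim\fe .
\end{equation}

\smallskip\textbf{Step 3: the intermediary flow.} Now take $\psi=\tilde u\cdot v+\tilde\theta(|v|^2-5)/2$. Since $\nabla\cdot\tilde u=0$,
\[
v\cdot\nabla\psi=A(v):\nabla\tilde u+\tfrac12(|v|^2-5)v\cdot\nabla\tilde\theta .
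\]
The polynomials on the right are orthogonal to $\cN$, and Gaussian integration gives
\[
\tfrac12\la(\bP h)^2,v\cdot\nabla\psi\ra=u\otimes u:\nabla\tilde u+\tfrac52\theta u\cdot\nabla\tilde\theta .
\]
By \eqref{c3}, \eqref{corr} and \eqref{visc}, we may put this expression in place of $\e^{-1}\la h,v\cdot\nabla\psi\ra$ in \eqref{weak}, with an error $O(\fe)$. The remainder $\mathcal R$ contributes $\lessapprox\eta/\kappa=\delta$ to this error.

We then replace $(\tilde u,\tilde\theta)$ by $(u_E,\theta_E)$. In the terms linear in $h$ this costs $O(\sqrt\kappa)$. In the quadratic terms the integrand changes by at most a constant times
\[
\kappa^{-1}\mathbf 1_{\Sigma_\kappa}(|u|^2+\theta^2)+\mathbf 1_{\Omega_\kappa}(1+|h-g_E|_\mu^2).
\]
By \eqref{X} and Lemma \ref{l:static}, we arrive at
\[
\Big[\int_\Omega\la g,g_E\ra\Big]_0^t=\iint\Big(\la h,\p_tg_E\ra+u\otimes u:\nabla u_E+\tfrac52\theta u\cdot\nabla\theta_E\Big)+O\Big(\fe+\int_0^t\cE\Big).
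\]
Here $\la h,\p_tg_E\ra=u\cdot\p_tu_E+(\frac32\theta-\rho)\p_t\theta_E$. By \eqref{Euler}, the integrand equals
\begin{multline*}
(u-u_E)\otimes(u-u_E):\nabla u_E+\tfrac52(\theta-\theta_E)(u-u_E)\cdot\nabla\theta_E\\
+(u-u_E)\cdot\nabla\big(\tfrac12|u_E|^2+\tfrac54\theta_E^2\big)-u\cdot\nabla p_E+(\rho+\theta)u_E\cdot\nabla\theta_E .
\end{multline*}
The first line is $O(|h-g_E|_\mu^2)$ and is controlled by Lemma \ref{l:static}. The integral of the second line is $O(\fe)$, by \eqref{con} and the orthogonality of $u_E$ to gradients.
\end{proof}

\subsection{Balance of momentum under (B)}

\begin{proposition}\label{p:B}
Assume \textup{(B)}. Then \eqref{bal} holds with $\fe=\sqrt\cK+\sqrt\kappa+\sqrt\e$.
\end{proposition}

\begin{proof}
Let $\varrho=\int F$, $m=\e^{-1}\int vF$ and $\Pi=\e^{-2}\int AF$, so that $\la g,g_E\ra=m\cdot u_E$. The functions $\varrho$ and $m$ are continuous in time with values in $L^1(\Omega)$. By \eqref{young},
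\begin{equation}\label{mom}
\e|m|\lesssim\sqrt H+H,\qquad\int_{\Omega_\kappa}|m|\lesssim\sqrt\kappa+\e,\qquad\int_\Omega|\varrho-1|\lesssim\e .
\end{equation}

\smallskip\textbf{Step 1: the layer.} The functions of $v$ obeying the bounds in (B) form a tight, uniformly integrable family with mass bounded below. Hence $H\lesssim1$ and $\nu_F\sim\la v\ra$ in the layer. We claim that at almost every point there is a Maxwellian $\cM=\mu e^\ell$, with parameters in a compact set depending only on $\Lambda$, such that
\[
\int(\sqrt F-\sqrt\cM)^2\la v\ra\lesssim\min(1,D).
\]
If $D$ is below a small constant, take $\cM$ from Proposition \ref{p:hell}. It is close to $F$ in $L^1$. So its mass is bounded above and below, most of the mass lies in a fixed ball, and it does not concentrate on sets of small measure. These properties confine its parameters. If $D$ is above that constant, take $\cM=\mu$.

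By Cauchy-Schwarz and the bound on the third moment, $\int\la v\ra^2|F-\cM|\lesssim\min(1,\sqrt D)$. For our Maxwellians, $|\int v\cM|\lesssim|\nabla_v\ell(0)|$ and $|\int A\cM|\lesssim|\int v\cM|^2$. Therefore
\begin{equation}\label{mPi}
\e|m|\lesssim|\nabla_v\ell(0)|+\sqrt D,\qquad|\Pi|\lesssim|m|^2+\e^{-2}\sqrt D\qquad\text{in }(0,T)\times\Omega_\kappa .
\end{equation}

Choose $\beta_0\in C^1$, with $\beta_0'$ compactly supported, which equals the logarithm on a compact interval containing all the values $e^{\ell(v)}$, $v\in B_2$. Let $f=\beta_0(G)/\e$ and $w=\beta_0(\bar G)/\e$, and let $p$ be the projection of $f$ on $\cN$ in $L^2(B_2)$. Since $\|\e f-\ell\|_{L^2(B_2)}\lesssim\sqrt D$, we have
\[
\|f-p\|_{L^2(B_2)}+\|p-\ell/\e\|_{L^2(B_2)}\lesssim\sqrt D/\e .
\]
By \eqref{ren} and \eqref{Qb}, Proposition \ref{p:poinc} applies with $\|f\|_{L^\infty}\lesssim1/\e$, $S_1=C\fd/(\kappa\e^2)$ and $S_2=C\sqrt{\fd}/(\kappa\e^2)$. By \eqref{apr} and \eqref{DG}, its right side is $O(\cK+\e)$. On the omitted time interval we use $|m|^2\lesssim H/\e^2$, which holds in the layer. With \eqref{mPi} and \eqref{visc} we conclude that
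\begin{equation}\label{XB}
\frac1\kappa\int_0^T\!\!\int_{\Sigma_\kappa}|m|^2\lesssim\fe^2,\qquad\frac1\kappa\int_0^T\!\!\int_{\Sigma_\kappa}(|m|+|\Pi|)\lesssim\fe .
\end{equation}

\smallskip\textbf{Step 2: the balance.} Testing $\p_t\varrho+\nabla\cdot m=0$ with $\chi\phi$, and using \eqref{mom} and \eqref{XB}, we get $\int_0^t\!\int_\Omega m\cdot\nabla\phi=O(\fe)$ for each fixed smooth $\phi$. Testing the conservation of momentum with $\tilde u$ gives in the same way
\[
\Big[\int_\Omega m\cdot u_E\Big]_0^t=\int_0^t\!\!\int_{\Omega\setminus\Omega_\kappa}\big(m\cdot\p_tu_E+\Pi:\nabla u_E\big)+O(\fe).
\]
By \eqref{Euler}, the integrand equals
\[
\frac1{\e^2}\int A(v-\e u_E)F\dd v:\nabla u_E+m\cdot\nabla\big(\tfrac12|u_E|^2-p_E\big)-\tfrac12\varrho\,u_E\cdot\nabla|u_E|^2 .
\]
The last two terms contribute $O(\fe)$, by \eqref{mom} and the bound just obtained from the mass equation. Since $M_E=e^{\e^2|u_E|^2/2}\mu(v-\e u_E)$, Lemma \ref{l:flux}, applied to a translate and multiple of $F$, bounds the first term by $C\e^{-2}(H(F|M_E)+\sqrt D)$. Now \eqref{visc} finishes the proof.
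\end{proof}

\section{Main theorem}\label{s:main}

\begin{theorem}[Main Theorem]\label{main}
Let $\Omega\subset\R^3$ be a smooth bounded domain, and let $(u_E,\theta_E,p_E)$ be a smooth solution of \eqref{Euler} on $[0,T]\times\bar\Omega$. Let $\e\to0$ and $\kappa=\kappa(\e)\to0$, and let $F=F^\e$ be renormalized solutions of \eqref{B}, \eqref{BC} satisfying \eqref{stand}. Assume either \textup{(A)}, and put $s_0=(1-4q)/16$, or \textup{(B)}, and put $s_0=1/2$. Then for small $\e$,
\begin{equation}\label{est}
\sup_{0\le t\le T}\cE(t)+\cD(T)+\cW(T)\lesssim\cE(0)+\sqrt\cK+\sqrt\kappa+\e^{s_0}.
\end{equation}
If moreover $\cE(0)\to0$, the following statements are equivalent:
\begin{enumerate}
\item $\sup_{0\le t\le T}\cE(t)\to0$;
\item $\e^{-1}\int(F(T)-\mu)\,\xi\dd v\to\la g_E(T),\xi\ra$ weakly in $L^1(\Omega)$ for each $\xi\in\cN$;
\item $\cD(T)+\cW(T)\to0$;
\item $\cK\to0$.
\end{enumerate}
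When $\alpha/\e\to\infty$, in particular for diffuse reflection, they are also equivalent to
\begin{equation}\label{kato}
\frac1{\kappa\e^4}\int_0^T\!\!\int_{\{d(x)<\kappa\}}D(F)\dd x\dd t\to0 .
\end{equation}
\end{theorem}

\begin{proof}
Subtract \eqref{Eid} at time $0$ from \eqref{Eid} at time $t$. The entropy inequality \eqref{ent} and Proposition \ref{p:A} or \ref{p:B} give
\[
\cE(t)+\cD(t)+\cW(t)\le\cE(0)+C\int_0^t\cE(s)\dd s+C\big(\sqrt\cK+\sqrt\kappa+\e^{s_0}\big).
\]
The function $\cE$ is bounded, by \eqref{Eid} and Lemma \ref{l:static}. Gronwall's inequality yields \eqref{est}, and with it (4)$\Rightarrow$(1).

By Lemma \ref{l:static}, $\cE(t)\to0$ implies $g(t)\to g_E(t)$ in $L^1(\la v\ra^2\mu\dd v\dd x)$. At $t=T$ this gives (1)$\Rightarrow$(2). At $t=0$, together with \eqref{Eid}, it shows that $\cH(0)\to\frac12\|g_E\|^2$. If (2) holds, then \eqref{Eid} and $\cE(T)\ge0$ give $\liminf\cH(T)\ge\frac12\|g_E\|^2$, and (3) follows from \eqref{ent}. The implication (3)$\Rightarrow$(4) holds because $\e/\alpha\le C_0$. Finally $\cW(T)\le C_0$, so (4) reduces to \eqref{kato} when $\alpha/\e\to\infty$.
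\end{proof}

\begin{remark}
The implication \textup{(3)}$\Rightarrow$\textup{(1)} is the one asked about in \cite{BGP}. As with Kato's theorem, we do not decide whether \eqref{kato} holds. For diffuse walls the theorem says that any failure of the Euler limit requires an anomalous production of entropy within $1/\e$ mean free paths of the wall.
\end{remark}

\begin{remark}
The exponent $1/4$ reflects two demands on the window. The dense points in Lemma \ref{l:source} require $\eta\ll\kappa$, and the dispersion estimate of Lemma \ref{l:bad} requires $(\e/\eta)^{2/3}\ll\kappa\eta$. We do not expect it to be optimal.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BGL} C. Bardos, F. Golse, C. D. Levermore, \emph{Fluid dynamic limits of kinetic equations II. Convergence proofs for the Boltzmann equation}, Comm. Pure Appl. Math. 46 (1993).

\bibitem{BGP} C. Bardos, F. Golse, L. Paillard, \emph{The incompressible Euler limit of the Boltzmann equation with accommodation boundary condition}, Commun. Math. Sci. 10 (2012); arXiv:1111.0340.

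\bibitem{BN} C. Bardos, T. T. Nguyen, \emph{Remarks on the inviscid limit for the compressible flows}, arXiv:1410.4952.

\bibitem{BNR} K. Bhandari, \v S. Ne\v casov\'a, A. Roy, \emph{Boundary layer criterion for the low Mach number and inviscid limits in compressible fluid-rigid body interaction}, arXiv:2610.35441.

\bibitem{BE} G. Bianchi, H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991).

\bibitem{CJK} Y. Cao, J. Jang, C. Kim, \emph{Passage from the Boltzmann equation with diffuse boundary to the incompressible Euler equation with heat convection}, arXiv:2104.02169.

\bibitem{CIP} C. Cercignani, R. Illner, M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{DMV} L. Desvillettes, C. Mouhot, C. Villani, \emph{Celebrating Cercignani's conjecture for the Boltzmann equation}, arXiv:1009.4006.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. 130 (1989).

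\bibitem{Go} F. Golse, \emph{From the Boltzmann equation to the Euler equations in the presence of boundaries}, arXiv:1111.0344.

\bibitem{GL} F. Golse, C. D. Levermore, \emph{Stokes-Fourier and acoustic limits for the Boltzmann equation: convergence proofs}, Comm. Pure Appl. Math. 55 (2002).

\bibitem{GSR1} F. Golse, L. Saint-Raymond, \emph{Velocity averaging in $L^1$ for the transport equation}, C. R. Math. Acad. Sci. Paris 334 (2002).

\bibitem{GSR2} F. Golse, L. Saint-Raymond, \emph{The incompressible Navier-Stokes limit of the Boltzmann equation for hard cutoff potentials}, J. Math. Pures Appl. 91 (2009), 508--552.

\bibitem{JK} J. Jang, C. Kim, \emph{Incompressible Euler limit from Boltzmann equation with diffuse boundary condition for analytic data}, arXiv:2005.12192.

\bibitem{JM} N. Jiang, N. Masmoudi, \emph{Boundary layers and incompressible Navier-Stokes-Fourier limit of the Boltzmann equation in bounded domain (I)}, Comm. Pure Appl. Math. 70 (2017); arXiv:1510.02977.

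\bibitem{JWWZ} N. Jiang, C. Wang, Y. Wu, Z. Zhang, \emph{Incompressible Euler limit from the Boltzmann equation with Maxwell reflection boundary condition in the half-space}, arXiv:2506.18420.

\bibitem{Kato} T. Kato, \emph{Remarks on zero viscosity limit for nonstationary Navier-Stokes flows with boundary}, in Seminar on Nonlinear Partial Differential Equations, MSRI Publ. 2, Springer, 1984.

\bibitem{KN} C. Kim, T. T. Nguyen, \emph{Validity of Prandtl's boundary layer from the Boltzmann theory}, preprint, 2024.

\bibitem{LM} P.-L. Lions, N. Masmoudi, \emph{From the Boltzmann equations to the equations of incompressible fluid mechanics I, II}, Arch. Ration. Mech. Anal. 158 (2001).

\bibitem{Mi} S. Mischler, \emph{Kinetic equations with Maxwell boundary conditions}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).

\bibitem{SR} L. Saint-Raymond, \emph{Convergence of solutions to the Boltzmann equation in the incompressible Euler limit}, Arch. Ration. Mech. Anal. 166 (2003), 47--80.

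\bibitem{Su} F. Sueur, \emph{On the inviscid limit for the compressible Navier-Stokes system in an impermeable bounded domain}, arXiv:1203.5187.

\end{thebibliography}

\end{document}
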